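\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Ob{\mathbb O}
\def\V{\mathbb V}
\def\MM{\overline{\mathcal M}}
\def\MH{\widehat{\mathcal M}}
\def\LL{\check L}
\def\s{\mathbf s}
\def\ori{\mathfrak o}
\newcommand{\abs}[1]{{\lvert#1\rvert}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Open Strings and Chern-Simons Theory]{Open Strings in the Cotangent Bundle and Chern-Simons Theory in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count perturbed holomorphic curves of any genus, with any number of boundary circles, in the cotangent bundle of a punctured rational homology three-sphere. We prove that their generating function is the free energy of perturbative $U(N)$ Chern-Simons theory, as Witten predicted in 1992. The equality is exact, with no change of the coupling constant. It rests on a vanishing theorem for Euler numbers of the obstruction bundle over the compactified moduli spaces of bordered Riemann surfaces. In particular, the count of pairs of pants is the Casson-Walker invariant, up to a framing term, and the counts are nontrivial in every genus.
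\end{abstract}

\maketitle

\section{Introduction}

Witten argued in \cite{witten} that open topological string theory in the cotangent bundle of a three-manifold $L$, with $N$ branes on the zero section, is $U(N)$ Chern-Simons theory on $L$. That is, the virtual number of holomorphic curves of genus $g$ with $b$ boundary circles in $(T^*L,L)$ should be the sum of the Feynman integrals of the ribbon graphs of that topology. This identity is the starting point of large $N$ duality for topological strings \cite{gv}. All the curves in question are constant, so its content lies in the obstruction bundle over the moduli space of bordered surfaces and in the behavior of that bundle at the corners.

The moduli spaces were constructed by Liu \cite{liu}. Harrelson, Voronov, and Z\'u\~niga \cite{hvz} described their boundary by a Quantum Master Equation, as the case of a point target in an open-closed Gromov-Witten theory of all genera. A chain-level theory for general Lagrangians has since been built by Hirschi and Hugtenburg \cite{hh}. Two operations in the master equation stand between such a theory and numerical invariants: $\Delta_o$, which joins two boundary points, and $\Delta_{\mathrm{co}}$, which collapses a boundary circle. The accepted remedy is to count, along with smooth curves, nodal curves whose nodes are opened along chains bounding the diagonal of $L$ and $L$ itself. See \cite{fukaya:cy,welschinger,st} for disks and \cite{iacovino} for higher genus.

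We carry out this count for a rational homology sphere $L$ with one point sent to infinity, and obtain rational numbers $F_{g,b}$ depending on a framing. Our main result, Theorem~\ref{main}, is Witten's identity
\begin{equation}\label{witten}
\sum_{\substack{g\ge0,\ b\ge1\\ 2g-2+b>0}} F_{g,b}\,\lambda^{2g-2+b}N^b=\log Z^{\mathrm{CS}}_{N}(\lambda).
\end{equation}
The right-hand side is the perturbative Chern-Simons invariant of Kontsevich \cite{kontsevich} and Kuperberg-Thurston \cite{kt}, evaluated on $\mathfrak{gl}_N$. We use it in the form given by Lescop \cite{lescop}.

The closest earlier theorem is that of Fukaya and Oh \cite{fukaya-oh}, who treated zero loops by matching disks in $T^*L$ with gradient trees. Fukaya \cite{fukaya:morse}, Watanabe \cite{watanabe}, and Shimizu \cite{shimizu} developed counts of gradient graphs with loops and related them to Chern-Simons theory, without holomorphic curves. Costello \cite{costello} produced forms on moduli space from the gauge theory. Iacovino \cite{iacovino} proposed an all-genus formalism in which constant curves are related to Chern-Simons diagrams. Ekholm and Shende \cite{es} avoid constant curves and encode their expected effect in skein relations. We know of no earlier derivation of \eqref{witten} from the Cauchy-Riemann equation.

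A dimension count, as in Witten's argument, shows that the perturbed curves concentrate near trivalent graphs in $L$. It does not determine what sits at a vertex: a surface of any topology with three boundary points has the right dimension. Such surfaces could change the coupling constant by a power series. Theorem~\ref{vanishing} shows that they all cancel, except for the disk. Its proof combines Kontsevich's involution at a bivalent vertex \cite{kontsevich} with a deformation modeled on the homotopy units of \cite{fooo}.

Because of the point at infinity, both sides of \eqref{witten} vanish for $S^3$ with the standard framing of $\R^3$. Thus we do not compute the partition function of the closed sphere that appears in \cite{gv}. Nor do we compare the perturbative invariant with the Reshetikhin-Turaev invariants, or our count with the theory of \cite{hh}.

\subsection{Convention on Multisections}\label{multi}

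Symmetric perturbations have to be multivalued. A \emph{multisection} of an orbibundle is given in each chart by finitely many continuous, piecewise smooth sections, its \emph{branches}. They carry positive rational weights of sum one, and the weighted family is invariant under isotropy; see \cite{fukaya-ono,cms}. Two multisections are equal if they locally have the same weighted branches, after splitting weights. Multisections may be pulled back, multiplied by functions, and added. In a sum or a direct sum one takes all combinations of branches and multiplies the weights. A \emph{zero} is a zero of some branch. The base may be a weighted branched orbifold \cite{cms}.

We use two standard facts about a multisection with compact zero set. If the rank exceeds the dimension of the base, then adding a small generic multisection supported near the zeros removes them. If the rank equals the dimension, the bundle is oriented relative to the base, and no zero lies on the boundary, then the weighted signed number of zeros of a small generic perturbation is well defined. This number is the \emph{degree}. It is multiplicative under products, and it vanishes on the boundary of a base of one dimension higher over which the multisection extends with compact zero set.

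\section{The Collared Moduli Space}\label{moduli}

A \emph{type} $\tau$ is the topological type of a compact connected oriented surface of genus $g$ with $b\ge1$ boundary circles and a set $J$ of $m$ labeled boundary points. The circles are not labeled. Put $h=2g+b-1$. We consider only stable types, for which $2h-2+m>0$. Liu's space $\MM_\tau$ of stable surfaces of type $\tau$ is a compact connected orbifold with corners of dimension
\[
d_\tau=3h-3+m,
\]
see \cite{liu} and \cite[Section 2]{hvz}. Interior nodes occur in codimension two. The corners are produced by the \emph{real nodes}. These are the H nodes, at which two boundary points are joined, and the E nodes, at which a circle without marked points has collapsed.

The double $\Sigma_\C$ of $\Sigma\in\MM_\tau$ is a stable real curve of genus $h$. Taking real parts of cohomology groups, we obtain orbibundles with fibers
\[
\Ob_\tau=H^1(\Sigma_\C,\mathcal O)_\R,\qquad \V_\tau=H^1(\Sigma_\C,\mathcal O(-J))_\R,
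\]
and a surjection $\V_\tau\to\Ob_\tau$. The rank of $\Ob_\tau$ is $h$. A $(0,1)$-form $\nu$ on $\Sigma$ that vanishes near the boundary and the nodes has a class $[\nu]\in\V_\tau$, obtained by reflection. By Serre duality, every class arises in this way.

A \emph{direction} of an H node is an ordering $(p,p')$ of its preimages in the normalization. A direction of an E node, with preimage $p$, is a sign. The \emph{jump} of a function $w$ at a directed node is $w(p')-w(p)$ or $\pm\im w(p)$, respectively. The normalization sequence of $\Sigma_\C$ assigns to each directed real node $e$ a class $[e]\in\Ob_\tau$ with the following property. Normalize $\Sigma$ at some of its real nodes and prescribe jumps $a_e\in\R$ there. Then the equation $\dbar w=\nu$ has a solution with these jumps, real on the boundary and at the remaining E nodes, if and only if
\begin{equation}\label{solvable}
[\nu]+\sum_e a_e[e]=0\quad\text{in }\Ob_\tau .
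\end{equation}
The solution is unique up to a real constant.

\emph{Cutting} $\Sigma$ at $l$ of its H nodes produces pieces of stable types $\tau_a$, on which the preimages of the nodes are new marked points. The pieces are the vertices of a connected graph $\Gamma$ with $l$ edges and with legs $J$. We have $d_\tau=l+\sum_a d_{\tau_a}$, a natural map $\bigoplus_a\V_{\tau_a}\to\V_\tau$, and an exact sequence
\begin{equation}\label{cut}
0\to H^1(\Gamma;\R)\to\Ob_\tau\to\bigoplus_a\Ob_{\tau_a}\to0 .
\end{equation}
The first map sends the cochain dual to an edge $e$ to $[e]$. In particular, $[e]=0$ for a separating H node. The composite $\bigoplus\V_{\tau_a}\to\V_\tau\to\Ob_\tau\to\bigoplus\Ob_{\tau_a}$ is the sum of the natural surjections.

The \emph{collared moduli space} $\MH_\tau$ consists of surfaces $\Sigma\in\MM_\tau$ with a \emph{length} $t_e\in[0,\infty)$ at each real node. It is obtained by attaching an external collar to every face of $\MM_\tau$, and it has no boundary. Real nodes of positive length are called \emph{edges}. The \emph{open cells} are the strata on which every node is an edge. We pull back $\Ob_\tau$ and $\V_\tau$ to $\MH_\tau$.

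Let $S$ be a finite set with $\abs S\ge d_\tau$. In the \emph{labeled} space $\MH_\tau^S$, every edge carries a direction and a label $i(e)\in S$, and different edges have different labels. A point with $k$ edges gets the weight
\begin{equation}\label{weight}
\frac{(\abs S-k)!}{2^k\,\abs S!},
\end{equation}
which is the probability of its labeling. Summing over the labels and directions of one edge gives the weight for $k-1$ edges. Hence $\MH^S_\tau$ is a weighted branched orbifold without boundary.

When a surface is cut into pieces, a random labeling can be produced in three stages. First label and direct the edges that are cut. Then choose random disjoint sets $S_a$ of unused labels with $\abs{S_a}=d_{\tau_a}$. Finally, label the pieces independently from the sets $S_a$. So the weighted space of such surfaces is an average of products of the spaces $\MH_{\tau_a}^{S_a}$. We call this the \emph{splitting of labels}.

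\section{Orientation}

Signs are governed by the line bundle $\ori_\tau=\det T\MM_\tau\otimes\det(\Ob_\tau\otimes\R^3)$. Since three is odd, we may replace $\Ob_\tau\otimes\R^3$ here by $\Ob_\tau$.

\begin{prop}\label{sign}
The bundle $\ori_\tau$ is orientable. A permutation of $J$ that preserves $\tau$ acts on its orientations by its sign.
\end{prop}

\begin{proof}
It is enough to work over the locus of smooth surfaces, whose complement in the interior has codimension two. With labeled circles the moduli space is orientable \cite[Theorem 4.14]{liu}. By \cite[Proposition 3.1]{hvz}, rotating the $k$ points on one circle acts on its orientation by $(-1)^{k-1}$, and exchanging two circles with $k$ points each acts by $(-1)^{(k-1)^2}$. Hodge theory identifies $\Ob_\tau$ with $H^1(\Sigma;\R)$. A mapping class acts on the determinant of this space by the sign of its permutation of the circles. So the rotation acts on $\ori_\tau$ by $(-1)^{k-1}$ and the exchange by $(-1)^k$. In both cases, including $k=0$ in the second, this is the sign of the induced permutation of $J$.
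\end{proof}

For $m>0$ we orient $\ori_\tau$ arbitrarily. For $m=0$ we choose between the two orientations as follows. A trivalent ribbon graph $\Gamma$ of type $(g,b)$, with vertex set $V$ and set of directed edges $E$, indexes an open cell $(0,\infty)^E$ whose surfaces are unions of three-pointed disks. Consider the exact sequence
\[
0\to\R^3\to(\R^3)^V\to(\R^3)^E\to H^1(\Gamma;\R^3)\to0 .
\]
It turns an orientation of $\ori_\tau$ into one of the virtual space $(\R^3)^V\oplus\bigoplus_e(\R-\R^3)$. Each summand $\R-\R^3$ is oriented and even, so we get an orientation of $(\R^3)^V$. The \emph{Feynman orientation} of $(\R^3)^V$ is defined differently \cite{kt,lescop}. One matches the three coordinates at each vertex with its half-edges, in their cyclic order, and lists the half-edges edge by edge, tail before head.

\begin{prop}\label{feynman}
One of the two orientations of $\ori_{(g,b)}$ induces the Feynman orientation for all trivalent ribbon graphs of type $(g,b)$.
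\end{prop}

\begin{proof}
Reversing an edge changes both orientations by $-1$. Any two such graphs are connected by flips \cite{hatcher}. So suppose that contracting an edge in $\Gamma$ and an edge in $\Gamma'$ gives the same graph, with half-edges $1,2,3,4$ at the new vertex. Under either convention, each of $\Gamma,\Gamma'$ induces an orientation for the contracted graph, as the face where that edge has length zero. For $\ori_\tau$ the two induced orientations are opposite, because the two cells are attached at the two ends of the moduli interval of four-pointed disks. For the Feynman convention they are given by one rule applied to the orders $(1,2,3,4)$ and $(2,3,4,1)$, so they are opposite as well. Hence the ratio of the two conventions does not change under a flip.
\end{proof}

We use this orientation from now on.

\section{The Local Model}\label{local}

Fix $K\ge3$. From now on all types have $d_\tau\le K$ and all label sets lie in $\{1,\dots,K\}$. Choose unit vectors $v_1,\dots,v_K\in\R^3$ with the following property.
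\begin{itemize}
\item[(D)] If a connected graph with $k\ge2$ vertices and $l$ edges is drawn in $\R^3$ by segments of positive length, parallel to $l$ differently labeled vectors $v_i$, then $2l\le3k-4$.
\end{itemize}
Generic vectors have this property by Sard's theorem, since drawings modulo translations and dilations depend on $3k-4$ parameters. In particular, no two of the $v_i$ are parallel. We write $v_e$ for $v_{i(e)}$.

Call a labeled graph \emph{drawable} if there is a sequence of maps from its vertices to $\R^3$ in which every edge $e$ has positive length and its direction tends to $\pm v_e$. Legs impose no condition, but they count towards valence.

\begin{lem}\label{four}
A connected drawable graph with at least two vertices, all of valence at least three, has at least four legs.
\end{lem}

\begin{proof}
We use induction on the number of vertices. Rescale the drawings to diameter one and pass to a limit. Contract the connected subgraphs formed by the edges whose lengths tend to zero. These subgraphs have fewer vertices, so by induction the contracted graph again has all valences at least three. It has $k\ge2$ vertices and $l$ edges, and (D) applies to it. Thus the number of legs is at least $3k-2l\ge4$.
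\end{proof}

\begin{df}
A \emph{system} $s$ assigns to each type a multisection $s_\tau$ of $\V_\tau\otimes\R^3$ over $\MH_\tau$. It must be invariant under renaming marked points and extend continuously to infinite lengths. It must also be \emph{consistent}: for some $T$, wherever an H edge has length at least $T$, the multisection $s_\tau$ is the image of the direct sum of the $s_{\tau_a}$ on the pieces obtained by cutting that edge.

A \emph{perturbation} $\nu$ is defined in the same way, with classes replaced by $\C^3$-valued $(0,1)$-forms on the fibers of the universal surface that vanish in a neighborhood of its boundary and nodes.
\end{df}

Perturbations are multivalued versions of the data used in \cite{rt,seidel}. A perturbation gives a system $s=[\nu]$. The \emph{total section} of a system is the multisection
\[
\s_\tau=s_\tau+\sum_e t_e\,[e]\otimes v_e
\]
of $\Ob_\tau\otimes\R^3$ over $\MH^S_\tau$. The expected dimension of its zero set is $d_\tau-3h=m-3$. If $s=[\nu]$, then by \eqref{solvable} its zeros are the solutions, modulo translation by $\R^3$, of the linear problem
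\begin{equation}\label{linear}
\dbar w=\nu,\qquad w(\del\Sigma)\subset\R^3,\qquad \text{the jump of $w$ at each edge $e$ is }t_ev_e .
\end{equation}

Systems and perturbations are built by induction on $d_\tau$. Consistency prescribes the data where some H edge is long, and the prescriptions agree on overlaps. One extends them by a cutoff function and increases $T$. The same procedure works for families that are already given on the boundary of a parameter cube. Sums and scalar multiples of systems are systems. So a small compactly supported change on one type extends to a uniformly small change of the whole system.

One collar is exceptional. If $m=0$, $b=1$, and the only circle has collapsed to a node $e$, then $[e]=0$ and $\s_\tau$ extends to $t_e=\infty$. In this case we include the length $\infty$ in $\MH_\tau$.

An \emph{end} of $\s_\tau$ is a sequence in $\MH_\tau^S$ with no convergent subsequence, along which some branches of $\s_\tau$ tend to zero. If there are no ends, then $\s_\tau$ is bounded away from zero outside a compact set. In that case its degree, or the absence of zeros, is preserved by uniformly small changes.

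\begin{lem}\label{ends}
Given an end, pass to a subsequence and cut the H edges whose lengths tend to infinity. The resulting graph $\Gamma$ is drawable and has at least two vertices. Each piece converges to a zero of its own total section.
\end{lem}

\begin{proof}
We may assume that the underlying surfaces converge and the labeled edges stay the same. Since $s$ is bounded, so is $\sum t_e[e]\otimes v_e$.

We first bound the lengths of the E edges. Cut all H edges and project to the last term of \eqref{cut}, which kills their classes. A holomorphic function on a piece is constant, and it is real if the piece has any boundary left. By \eqref{solvable}, the classes of the E edges therefore remain independent, unless all circles are E edges. In that case the only relation is $\sum\pm[e]=0$, so the differences $\pm t_ev_e\mp t_{e'}v_{e'}$ are bounded. As $v_e$ and $v_{e'}$ are not parallel, the E lengths are bounded except in the exceptional collar, which is compact.

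So some H lengths diverge, and we may assume that the other lengths converge. The image of $\s_\tau$ in $\bigoplus\Ob_{\tau_a}\otimes\R^3$ is $\bigoplus\s_{\tau_a}$, which proves the last assertion. The cochain $(t_ev_e)$ on $\Gamma$ has a bounded class in $H^1(\Gamma;\R^3)$, so it differs from a coboundary by a bounded amount. This gives points $x_a\in\R^3$ with $x_{a'}-x_a=t_ev_e+O(1)$ for each edge $e$ from $a$ to $a'$. Hence $\Gamma$ is drawable and has no loops.
\end{proof}

Call a perturbation \emph{regular} if $\s_\tau$ has no zeros for $m\le2$, while for $m=3$ it has finitely many zeros, all nondegenerate and in open cells.

\begin{prop}\label{regular}
Regular perturbations exist. If a system has no zeros on types with $m\le2$, then it has no ends on types with $m\le3$.
\end{prop}

\begin{proof}
Let $m\le3$, and suppose that there are no zeros on types of smaller dimension with at most two points. Then every piece in Lemma~\ref{ends} has at least three points, which contradicts Lemma~\ref{four}. So there are no ends. In the inductive construction of $\nu$, the zero set on $\tau$ is therefore compact. A small generic compactly supported change makes $\s_\tau$ transverse to zero on every stratum.
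\end{proof}

For a system without zeros on types with $m\le2$, and for a three-pointed type $\tau$, let $c_\tau(S)\in\Q$ be the degree of $\s_\tau$ on $\MH^S_\tau$. For the disk it equals $\pm1$.

\section{Cancellation of Higher Vertices}

\begin{thm}\label{vanishing}
Let $s$ be a system whose total section has no zeros on types with at most two marked points. Then $c_\tau(S)=0$ for every three-pointed type $\tau$ other than the disk and for every $S$.
\end{thm}

\begin{proof}
We deform $s$ to data that ignore one marked point, for which the degree is zero. The deformation crosses walls coming from two-pointed surfaces. A second deformation shows that the walls cancel.

\emph{Step 1: Special points.}
We allow one or two marked points, named $1$ and $2$, to be \emph{special}. The other marked points, including all those created by cutting, are \emph{ordinary}. The bundle $\V_\tau$ is now formed with the ordinary points only. Each special point $j$ carries a parameter $r_j\in[0,1]$. We consider families of multisections depending on these parameters. Consistency means that each piece receives the data for its own special points and parameters, and that a piece without special points receives $s$. Lemma~\ref{ends} holds for such families with the same proof.

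In an end, a piece with fewer than three points must consist of one special point and one cut edge. Deleting such a piece and regarding its edge as a leg preserves the number of legs. Delete all of them and apply Lemma~\ref{four} to what remains. This gives the following list.
\begin{enumerate}
\item With one special point and $m\le2$, there are no ends.
\item With one special point and $m=3$, an end has a single long edge. It joins a two-pointed piece containing the special point to an ordinary three-pointed piece.
\item With two special points and $m=2$, an end has a single long edge. It joins two two-pointed pieces, each containing one special point.
\end{enumerate}
In cases (2) and (3) the long edge is separating, so its class is zero. For large length the total section is therefore the direct sum of those of the two pieces, and is independent of the length. We truncate these regions at a large length. The zero set becomes compact, and the degree on each new boundary face is a product, up to the splitting of labels.

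\emph{Step 2: Forgetting a point.}
Forgetting the point $1$ and stabilizing defines a continuous map $\pi_1:\MH_\tau\to\MH_{\tau\smallsetminus1}$, under which $\Ob$ and $\V$ pull back. A disk carrying $1$ is contracted in three cases. If its other distinguished points are two H nodes, they merge and their lengths are added. If they are an H node and a marked point, the node becomes that marked point and its length is dropped. If the only other one is an interior node, it becomes an E node of length zero.

Let $U_1\subset\MH^S_\tau$ be the open set where the first case occurs with two edges $e,e'$ of positive length. Outside $U_1$ the labels descend along $\pi_1$. There $\sum t_e[e]\otimes v_e$ is a pullback, because a dropped edge is separating. On $U_1$, direct $e$ and $e'$ successively through the disk, so that $[e]=[e']$ by the residue theorem. Exchange their lengths, their labels, and their directions relative to this choice. This is a weight-preserving involution of $U_1$ which fixes the underlying surface, the map $\pi_1$, and the sum $\sum t_e[e]\otimes v_e$. It reverses orientation, since it exchanges two collar coordinates. We conclude:
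\begin{itemize}
\item[(F)] If the total section of $s'$ has no zeros on $\tau\smallsetminus1$, then all zeros of the total section of $\pi_1^*s'$ lie in $U_1$. Its degree, whenever defined, is zero. The same holds in families.
\end{itemize}

On types with one special point, let $s^1$ be the image of $s$, and put $s^0=\pi_1^*s$. There are two types for which $\tau\smallsetminus1$ is unstable. On the three-pointed disk put $s^0=0$. For the one-pointed annulus, $\MH_\tau$ is a line. There let $s^0$ have two branches $\pm\kappa$, with $\kappa$ compactly supported and generic, so that the total section has no zeros. The description of $\pi_1$ shows that $s^0$ is consistent.

\emph{Step 3: General position.}
On types with two special points, let $D$ be the region where $1$ and $2$ lie on a disk whose only other distinguished point is an H edge. Let $t$ be the length of that edge, and put $t=0$ outside $D$. We claim that after a small change of $s$ the following hold.
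\begin{enumerate}
\item[(a)] The total section of $s^0$ has no zeros on types with $m\le2$.
\item[(b)] On two-pointed types with $h\ge2$, the total section of $\pi_1^*\pi_2^*s$ has no zeros outside $D$.
\end{enumerate}
In (a) there are no ends, by (1). In (b) the data are consistent outside $D$, and there are no ends by (3), once (a) holds. In both cases the dimension of the base is less than $3h$. So we can remove the zeros by a small generic change of $s$ near their compact image under the forgetful map. We do this for the finitely many types in turn, first for (a) and then for (b). Since none of the sections involved has ends, sufficiently small changes preserve the conditions already achieved, the hypothesis of the theorem, and the numbers $c_\tau(S)$.

\emph{Step 4: One parameter.}
Join $s^0$ to $s^1$ by a consistent family $s^r$. For a one-pointed type, $\MH_\tau^S\times[0,1]$ has dimension $3h-1$, there are no zeros at $r=0,1$, and there are no ends. So during the inductive construction we can arrange that
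\begin{enumerate}
\item[(c)] the total section of $s^r$ has no zeros on one-pointed types, for any $r$.
\end{enumerate}
For a two-pointed type $\alpha$ with one special point, the family has no ends and no zeros at $r=0,1$. Let $y_\alpha(S)$ be its degree on $\MH_\alpha^S\times[0,1]$.

Now let $\tau$ be a three-pointed type other than the disk, and make one of its points special. The degree at $r=1$ is $c_\tau(S)$. The degree at $r=0$ is defined by (2) and (a), and it vanishes by (F). The rest of the boundary of the truncated space $\MH^S_\tau\times[0,1]$ comes from (2). Therefore $c_\tau(S)$ is a linear combination of products $y_\alpha(S')\,c_{\tau'}(S'')$. It remains to prove that all the numbers $y_\alpha(S)$ vanish.

\emph{Step 5: Two parameters.}
On types with two special points, we define a family over the boundary of the square $[0,1]^2$. On the side $r_2=1$ take the image of $s^{r_1}$, with the point $2$ regarded as ordinary. On the side $r_1=0$ take
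\[
\pi_1^*s^{\rho},\qquad \rho=\min(1,r_2+t),
\]
where $2$ is the special point of $\tau\smallsetminus1$. On the three-pointed disk take zero. The term $t$ makes this family consistent: when the disk carrying $1$ and $2$ is cut off along a long edge, the remaining piece receives $s^1$, the image of the ordinary data. Define the other two sides by exchanging the roles of $1$ and $2$.

These prescriptions clearly agree at three of the corners. At $(0,0)$ they agree on $D$, and outside $D$ both are the pullback of $s$ under the map forgetting both points. If forgetting both points leaves an unstable disk, both are zero. The two-pointed annuli need a separate check. For them, $\pi_1$ and $\pi_2$ are the same map to the line of one-pointed annuli, and they induce the same identification of $\Ob$ up to sign. The prescriptions then agree because $s^0$ is invariant under $-1$. Extend the family consistently over the square.

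Let $\alpha$ be a two-pointed type, with both points special. There are no zeros over the corners, by (a), (b), (c) and the hypothesis on $s$. There are no ends over the sides, by (3). So each side has a degree. On the side $r_1=0$, a zero outside $U_1$ would project to a zero excluded by (c). Moreover, $U_1$ is disjoint from $D$, so the involution of Step 2 preserves the family. Hence this side has degree zero, and so does the side $r_2=0$.

Orient each of the remaining sides by its increasing parameter. The side $r_2=1$ has degree $y_\alpha(S)$. The side $r_1=1$ is obtained from it by transposing the two marked points. This transposition preserves the type, so by Proposition~\ref{sign} that side has degree $-y_\alpha(S)$. The two sides enter the boundary of the square with opposite signs. Together with (3), this shows that $2y_\alpha(S)$ is a linear combination of products $y_{\alpha'}(S')\,y_{\alpha''}(S'')$ with $d_{\alpha'},d_{\alpha''}<d_\alpha$. By induction on the dimension, $y_\alpha(S)=0$.
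\end{proof}

\section{A Gauge-Theoretic Counterpart}\label{gauge}

Let $L$ be an oriented rational homology three-sphere and $\LL=L\smallsetminus\{\infty\}$. Identify the end of $\LL$ with the complement of a ball in $\R^3$. Let $f$ be an oriented framing of $\LL$ that is standard on the end, and use the metric in which $f$ is orthonormal.

We recall some constructions from \cite{kt,lescop}. The space of pairs of distinct points of $\LL$ has a compactification $C_2(L)$, a manifold with corners with the rational homology of $S^2$. Its boundary consists of limits of pairs that collide or have a point tending to $\infty$. The limiting direction from the first point to the second defines a map $G:\del C_2(L)\to S^2$. Extend $G$ smoothly to a neighborhood of the boundary, so that $G(x,\exp_x(tv))=v$ for unit vectors $v$, read in the frame, and for uniformly small $t>0$. A \emph{propagating chain} $P_i$ is a smooth rational four-chain that equals $G^{-1}(v_i)$ near $\del C_2(L)$ and has no other boundary. It exists because $H_3(C_2(L);\Q)=0$.

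Let $\Gamma$ be a connected graph without legs or loops, with all valences at least three. Suppose that its edges are directed and have distinct labels in $\{1,\dots,K\}$. A \emph{configuration} of $\Gamma$ is a family of points $x_a\in\LL$, indexed by the vertices, such that $x_a\ne x_{a'}$ and $(x_a,x_{a'})\in P_{i(e)}$ for each edge $e$ from $a$ to $a'$. An \emph{approximate configuration} is a sequence of families $(x_a)$ such that for each edge there are pairs $(y,y')\in P_{i(e)}$ of distinct points with
\[
d(y,x_a)+d(y',x_{a'})=o\bigl(\min\{1,d(y,y')\}\bigr).
\]

\begin{lem}\label{position}
The chains $P_1,\dots,P_K$ may be chosen so that the following hold. Only trivalent graphs have approximate configurations, and each of these has a subsequence converging to a configuration. The configurations are finite in number and have distinct vertices. They are transverse solutions, with each edge in the interior of a four-simplex of its chain.
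\end{lem}

\begin{proof}
We first show that, in an approximate configuration, no vertex tends to $\infty$. Otherwise rescale the end so that the farthest vertex has norm one, and pass to a limit in $\R^3$. The compact part of $\LL$ shrinks to the origin. Any edge with an endpoint tending to $\infty$ approaches $\del C_2(L)$, so its direction tends to $v_e$. If no vertex converges to the origin, then $\Gamma$ is drawable, contrary to Lemma~\ref{four}. So identify the vertices at the origin, and contract all edges of limiting length zero. By Lemma~\ref{four}, each of the $k\ge1$ remaining vertices has valence at least three. Thus $2l\ge3k>3(k+1)-4$, contrary to (D).

We may therefore assume that the vertices converge in $\LL$. We proceed by induction on their number. A connected subgraph whose edges shrink to a point is drawable, as one sees in normal coordinates. It has at least four legs, so it is not all of $\Gamma$. Contracting all the shrinking edges would then give a configuration of a smaller graph that is not trivalent. This is excluded by induction. If two nonadjacent vertices had the same limit, identifying them would give the same contradiction.

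So the limit is a configuration with distinct vertices, and the configurations form a compact set. Move the chains by independent small generic diffeomorphisms supported away from $\del C_2(L)$. Since the labels are distinct, this makes the edge conditions transverse on all products of simplices and their faces. The expected dimension is $3\abs V-2\abs E$, which is zero for trivalent graphs and negative for the others. The conditions already obtained persist under small moves, because configurations for the moved chains give approximate configurations for the original ones.
\end{proof}

Take $K=3n$ and chains as in the lemma. For a trivalent graph $\Gamma$ as above, with cyclic orders $o$ at its vertices, let $I(\Gamma,o)$ be the number of its configurations. They are counted with the coefficients of the chains and with the signs given by the Feynman orientation. Reversing one cyclic order changes the sign of $I$. Put
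\[
z_n(L,f)=\frac1{2^{3n}(3n)!}\sum_\Gamma I(\Gamma,o)\,[\Gamma,o].
\]
The sum runs over connected trivalent graphs without loops, with $2n$ vertices and with labeled directed edges. The brackets denote the class modulo the AS and IHX relations. The element $z_n(L,f)$ depends only on $L$ and the homotopy class of $f$, and $\exp\sum_n z_n$ is the perturbative Chern-Simons invariant \cite{kontsevich,kt}. See \cite[Chapters 7 and 11]{lescop} for the proof and for the equality of this count with the configuration space integrals.

The weight system of $\mathfrak{gl}_N$ is
\[
W_N[\Gamma,o]=\sum_{o'}(-1)^{\abs{o-o'}}N^{b(\Gamma,o')},
\]
see \cite{bar-natan}. Here $o'$ runs over all choices of cyclic orders, $\abs{o-o'}$ is the number of vertices at which $o$ and $o'$ differ, and $b$ is the number of boundary circles of the ribbon graph. The free energy is $\log Z_N^{\mathrm{CS}}(\lambda)=\sum_{n\ge1}\lambda^nW_N(z_n)$, and
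\begin{equation}\label{ribbon}
W_N(z_n)=\frac1{2^{3n}(3n)!}\sum_\Gamma\sum_oI(\Gamma,o)\,N^{b(\Gamma,o)} .
\end{equation}

\section{Open Gromov-Witten Invariants}

Let $X=T^*\LL$, which the framing identifies with $\LL\times\R^3$. Let $J_X$ be the compatible almost complex structure defined by the metric. The horizontal lift of $f$ trivializes $TX$ as a Hermitian bundle, so a perturbation $\nu$ may be read as a $TX$-valued form. Over the end, $(X,\LL)$ is the standard pair $(\C^3,\R^3)$. Thus every disk bundle in $X$ has bounded geometry.

Fix $(g,b)$ with $b\ge1$ and $n=2g-2+b\ge1$. Put $K=d_{(g,b)}=3n$ and $S=\{1,\dots,K\}$. Choose vectors $v_i$ satisfying (D), a regular perturbation $\nu$, and chains $P_i$ as in Lemma~\ref{position}.

\begin{df}\label{curve}
An \emph{$\epsilon$-curve} of type $(g,b)$ consists of a point of $\MH^S_{(g,b)}$, a branch of $\nu$ there, and a map $u$ from the surface, normalized at its edges, to the disk bundle of radius two in $X$. We require the following.
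\begin{enumerate}
\item We have $\dbar_{J_X}u=\epsilon\nu$, and $u$ maps the boundary and the E nodes of length zero to $\LL$.
\item At each H edge, $(u(p),u(p'))\in P_{i(e)}$ and $d(u(p),u(p'))=\epsilon t_e$.
\item At each E edge, $u(p)\in\LL\times\{\pm\epsilon t_ev_e\}$ and $\epsilon t_e\le1$. The sign is the direction of the edge.
\end{enumerate}
\end{df}

Curves without edges are ordinary perturbed holomorphic curves. Conditions (2) and (3) continue the boundary faces $\Delta_o$ and $\Delta_{\mathrm{co}}$ of their moduli space along chains bounding the diagonal and the zero section.

The weight of an $\epsilon$-curve is the product of \eqref{weight}, the weight of the branch, and the coefficients of the simplices met in (2), divided by the number of automorphisms. A nondegenerate curve also has a sign. Each component of $u$ has small image, as we shall see, so the frame identifies its linearized operator with a deformation of $\dbar$ on $(\C^3,\R^3)$. Each edge condition contributes an oriented even virtual space, which is $\R-\R^3$ for a short edge. The normalization sequence thus identifies the determinant line of the problem with $\ori_{(g,b)}\otimes\det\R^3$, and we have oriented this line.

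\begin{thm}\label{main}
For all sufficiently small $\epsilon>0$, there are finitely many $\epsilon$-curves of type $(g,b)$, and all are nondegenerate. Their weighted signed number $F_{g,b}(L,f)$ is the coefficient of $N^b$ in $W_N\bigl(z_{2g-2+b}(L,f)\bigr)$. In particular, it is independent of $\epsilon$, $v_i$, $\nu$, and $P_i$, and Equation~\eqref{witten} holds.
\end{thm}

\begin{proof}
Call a \emph{model} a trivalent graph $\Gamma$ with a configuration $(x_a)$, together with a three-pointed type $\tau_a$ and a zero of $\s_{\tau_a}$ for each vertex $a$. The marked points of $\tau_a$ are the half-edges at $a$. We require that all labels be distinct and that the glued surface have type $(g,b)$. There are finitely many models. We show that for small $\epsilon$ they are in bijection with the $\epsilon$-curves, and then we count them.

\emph{Step 1: Convergence to a model.}
Take a sequence of $\epsilon$-curves with $\epsilon\to0$. After passing to a subsequence, the underlying stable surfaces converge, the labeled edges stay the same, and the lengths converge in $[0,\infty]$. The symplectic form has a primitive vanishing on $\LL$. So on each connected component of the normalized surface,
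\[
\tfrac12\int\abs{du}^2=\int\abs{\dbar_{J_X}u}^2=O(\epsilon^2).
\]
Magnify $X$ by $1/\epsilon$ around a point in the image of that component. The maps now have bounded energy and are holomorphic on the necks. The targets have uniformly bounded geometry and converge to $\C^3$. The Lagrangians converge to a translate of $\R^3$ or leave every compact set. Monotonicity bounds the diameters, and Gromov compactness for degenerating bordered surfaces applies \cite{is,liu}. There are no bubbles, because holomorphic spheres and disks in $(\C^3,\R^3)$ are constant. Hence each component has diameter $O(\epsilon)$. The rescaled maps converge to a solution of $\dbar w=\nu$ that is continuous at the new nodes and satisfies the boundary condition, also at new E nodes.

On a component that meets $\LL$, the E lengths are therefore bounded. A component that does not meet $\LL$ is the whole surface, with all circles being E edges. If there are at least two, their lengths are bounded because the $v_i$ are not parallel. If there is only one, we are in the compact exceptional collar.

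Cut the H edges whose lengths tend to infinity, and let $\Gamma$ be the resulting graph. At the other H edges, condition (2) reads $u(p')=\exp_{u(p)}(\epsilon t_ev_e)$. So each piece has diameter $O(\epsilon)$ and converges, after rescaling, to a solution of \eqref{linear}. By consistency, the limit is a zero of its own total section. The same conclusion holds in the exceptional collar, where $[e]=0$. By regularity, each piece has at least three marked points. In particular, $\Gamma$ has at least one edge.

Since $t_e\to\infty$ on the edges of $\Gamma$, the distances $\epsilon t_e$ are much larger than the diameters of the pieces. So $\Gamma$ has no loops, and choosing a boundary point on each piece gives an approximate configuration. By Lemma~\ref{position}, $\Gamma$ is trivalent and a subsequence converges to a configuration. Thus the limit is a model. Its zeros lie in open cells, so no new nodes have formed and the rescaled maps converge smoothly.

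\emph{Step 2: One curve near each model.}
Fix a model. For $x\in\LL$ use the chart $\Phi_x(\xi+i\eta)=(\exp_x\xi,\eta)$, which maps $(\C^3,\R^3)$ to $(X,\LL)$ near the origin. On the piece $a$ write $u=\Phi_{x_a}(\epsilon w_a)$, where $w_a$ vanishes at a chosen marked point. The unknowns are the points $x_a$, the maps $w_a$ of class $W^{1,q}$ with $q>2$, and the points of the open cells of the $\MH_{\tau_a}$.

Divide the Cauchy-Riemann equations and the conditions at the edges inside the pieces by $\epsilon$. The resulting equations extend smoothly to $\epsilon=0$. There they become the linear problems \eqref{linear}, which do not involve the $x_a$. The conditions at the edges of $\Gamma$ become $(x_a,x_{a'})\in P_{i(e)}$, and involve only the $x_a$. So the linearization at the model is block diagonal. Its blocks are invertible, by the regularity of $\nu$ and by Lemma~\ref{position}. The implicit function theorem gives exactly one $\epsilon$-curve near the model for small $\epsilon$, and this curve is nondegenerate. By Step 1, these are all the $\epsilon$-curves.

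\emph{Step 3: The count.}
A model has no automorphisms, since its edges are labeled and directed and each normalized component is smooth with a marked boundary point. By consistency, the weight of its branch is the product of the weights of the branches on the pieces. Because the linearization is block diagonal, the sign of the curve is the product of the sign of the configuration and the signs of the zeros, times a sign comparing orientations. As the spaces $\MH_{\tau_a}$ are connected, this last sign depends only on the directed graph $\Gamma$ and the types $\tau_a$.

Fix the labeled graph $\Gamma$, its configuration, and the types $\tau_a$, and sum over the zeros. By the splitting of labels, the result is a linear combination of products $\prod_ac_{\tau_a}(S_a)$. By Theorem~\ref{vanishing}, it vanishes unless every $\tau_a$ is a disk.

A choice of disks is a choice of cyclic orders $o$, and the glued surface is then the ribbon surface of $(\Gamma,o)$. The graph has $3n$ edges, so \eqref{weight} equals $1/(2^{3n}(3n)!)$. By Proposition~\ref{feynman}, the signs are those of $I(\Gamma,o)$. Hence
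\[
F_{g,b}(L,f)=\frac1{2^{3n}(3n)!}\sum_{(\Gamma,o)\text{ of type }(g,b)}I(\Gamma,o),
\]
which is the coefficient of $N^b$ in \eqref{ribbon}.
\end{proof}

\begin{rem}
The unperturbed moduli space is not compact, because a constant curve can move off to $\infty$. Some condition on the perturbation is therefore needed at the end, and ours is that $\nu$ be consistent and constant in the frame. The argument that keeps the vertices away from $\infty$ uses this condition only on the end. Over a compact set one could allow small perturbations depending on the point of $X$, and compare the counts by the usual cobordism. That comparison relies on the gluing theorem for holomorphic curves, which the proof above does not need, and we do not carry it out here.
\end{rem}

\section{Consequences}

\subsection{The invariant coming from pairs of pants}

Let $\theta$ be the planar theta graph, $\lambda_{\mathrm{CW}}$ the Casson-Walker invariant in Casson's normalization, and $p_1(f)$ the relative Pontryagin number of the framing. It is proved in \cite{kt,lescop} that
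\[
z_1(L,f)=\tfrac1{12}\bigl(6\lambda_{\mathrm{CW}}(L)+\tfrac14p_1(f)\bigr)[\theta].
\]
Since $W_N[\theta]=2N^3-2N$, Theorem~\ref{main} gives the following count.

\begin{prop}
The numbers of pairs of pants and of one-holed tori in $(T^*\LL,\LL)$ are
\[
F_{0,3}(L,f)=-F_{1,1}(L,f)=\lambda_{\mathrm{CW}}(L)+\frac{p_1(f)}{24}.
\]
\end{prop}

\subsection{The invariants coming from higher genus}

An integral homology sphere has a canonical framing, for which $p_1=0$. By the universality theorem of \cite{kt}, the values of $z_n$ on integral homology spheres with this framing span the space of connected trivalent graphs with $2n$ vertices, modulo AS and IHX.

\begin{prop}
For every stable type $(g,b)$ with $b\ge2$, there is an integral homology sphere, with its canonical framing, for which $F_{g,b}\ne0$.
\end{prop}

\begin{proof}
It suffices to find a connected graph with $2(2g-2+b)$ vertices whose weight has a nonzero coefficient at $N^b$. Inserting a bubble in an edge adds two vertices and multiplies the weight by $2N$. This passes from $(g,b)$ to $(g,b+1)$. The theta graph therefore settles genus zero, and it remains to treat $(g,2)$ with $g\ge1$.

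Take the circular ladder with $2g$ rungs. Up to sign, its weight is the trace of the $2g$th power of the split Casimir operator on $\mathfrak{sl}_N\otimes\mathfrak{sl}_N$. For $N\ge4$, the nonzero eigenvalues of this operator are $-2N$, $-N$, $2$, and $-2$. Their multiplicities are $1$, $2(N^2-1)$, $N^2(N-1)(N+3)/4$, and $N^2(N+1)(N-3)/4$. So the trace is
\[
(2N)^{2g}+2(N^2-1)N^{2g}+2^{2g-1}N^2(N^2-3).
\]
The coefficient of $N^2$ is $-4$ for $g=1$ and $-3\cdot2^{2g-1}$ for $g\ge2$.
\end{proof}

\end{document}
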